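\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
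\DeclareMathOperator{\re}{Re}

\title{Adiabatic theorem in the thermodynamic limit:\\ Interacting particles in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a generalised super-adiabatic theorem for the many-body Schr\"odinger equation in dimension $d\le3$, with error bounds that do not depend on the volume. The particles are fermions or bosons. They move in the continuum in a constant magnetic field and repel each other through a smooth, finite-range pair potential of arbitrary strength, without ultraviolet cutoff. The only spectral assumption is a gap above the ground states of the unperturbed Hamiltonian. The perturbation may be an electric field that closes this gap. The theorem holds to all orders, for times given by arbitrary inverse powers of the small parameters, and it passes to the thermodynamic limit. It justifies Kubo's formula and higher order response theory for these systems. For interacting particles, such results were previously restricted to lattice models.
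\end{abstract}

\section{Introduction}
We study fermions or bosons on the torus $\Lambda=\R^d/L\Z^d$, $d\le 3$, with the Hamiltonian
\begin{equation}\label{H}
H^\eps(t)=\sum_j\big(p_j^2+U(t,x_j)+\eps V(t,x_j)\big)+\sum_{i<j}w(x_i-x_j),\qquad t\in I\subset\R,
\end{equation}
in the limit $L\to\infty$. Here $p_j$ is the kinetic momentum in a constant magnetic field, $U$ is a bounded potential and $w\ge0$ is a smooth pair potential of finite range. The operator $H_0(t)$, obtained by setting $\eps=0$, is assumed to have a gap above its ground states. The potential $V$ has a bounded gradient, but its values may be of order $L$. Thus $H^\eps(t)$ need not be gapped for any fixed $\eps>0$.

Our main result concerns the equation $\ii\eta\,\partial_t\rho_t=[H^\eps(t),\rho_t]$ when $\delta:=\max(\eps,\eta)$ is small. For each $n$ we construct a small quasi-local deformation $\Pi_t$ of the ground state of $H_0(t)$. The solution that starts in $\Pi_{t_0}$ satisfies
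\begin{equation}\label{intro}
|\rho_t(A)-\Pi_t(A)|\le C_{n,A}\,\delta^n\qquad\text{for }|t-t_0|/\eta\le\delta^{-n}
\end{equation}
for all local observables $A$, including the current density. The constant does not depend on $L$. For $\eps=0$ this is the adiabatic theorem to all orders. For a static Hamiltonian it says that $\Pi$ is a non-equilibrium almost-stationary state (NEASS) in the sense of \cite{Teu}.

The first adiabatic theorem for general gapped interacting systems with a volume-independent error is due to Bachmann, De Roeck and Fraas \cite{BDF}. It was extended to lattice fermions in \cite{MT} and to perturbations that close the gap in \cite{Teu}. Henheik and Teufel \cite{HT1,HT2} took the thermodynamic limit, and \cite{HT1} is our starting point. Further extensions treat non-unique ground states and slower decay \cite{BTW}, and response at low temperature \cite{HLW}. One purpose of this theory is to derive Kubo's formula from the microscopic dynamics, see \cite{HT0}. All these works concern lattice models with bounded local terms. In the continuum, Kubo's formula has been justified for independent particles, e.g.\ in \cite{ES,BGKS}. We know of no earlier estimate like \eqref{intro} for the Hamiltonian \eqref{H}.

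The lattice proofs rest on Lieb--Robinson bounds, whereas velocities and local densities in \eqref{H} are unbounded. Continuum Lieb--Robinson bounds were obtained for smeared interactions in \cite{GNRS,HLS}. Lemm, Lu and Singh \cite{LLS} recently proved one without a cutoff for fermions in $d=1$, and they list adiabatic theory among the applications left open. Their bound grows exponentially in time. On the adiabatic time scale this gives a factor $\ee^{c/\eta}$, which no power of $\eta$ compensates.

We expand in a local basis, which turns \eqref{H} into a lattice model with infinitely many orbitals per site, and we truncate the energy at each site. This general approach is used in \cite{LLS} and, for lattice bosons, in \cite{KS}. The recursion for $\Pi_t$ is that of \cite{BDF,Teu}. Two problems remain.

First, a truncation is an extensive perturbation, and the truncated Hamiltonian is not known to be gapped. We show that the \emph{total} excitation energy controls all moments of the \emph{local} energy, uniformly in $L$. It follows that the terms of the truncated expansion act on the ground states almost like their untruncated versions, for which the gap is available.

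Second, the true solution has extensive excitation energy, so this estimate does not apply to it. We must exclude that rare regions send out very fast particles during the long time $1/\eta$. For this we damp particles above a position-dependent speed limit, and we prove that the damping has almost no effect. Local energy estimates of this kind go back to Fritz and Dobrushin \cite{FD} in classical mechanics. Caglioti, Marchioro and Pulvirenti \cite{CMP} reached $d=3$ by averaging forces along trajectories. We replace trajectories by an energy-weighted functional of interaction Morawetz type, cf.\ \cite{CKSTT}.

As on the lattice, the gap is a hypothesis. The Coulomb potential is not covered.

Section~\ref{frame} sets up the framework, Section~\ref{main} contains the results, and Section~\ref{proofs} derives them from two a priori estimates. Appendix~\ref{calc} provides a calculus for operators in the local basis. The two estimates are proved in Appendices~\ref{low} and~\ref{dyn}.

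\section{Mathematical framework}\label{frame}
We write $\jp{a}=(1+|a|^2)^{1/2}$. Constants in $\lesssim$ and $\Or$ may depend on the bounds in Section~\ref{ass} and on orders such as $m,n,s$. They never depend on $L$, the particle number, positions, times, $\eps$, $\eta$ or the cutoff $K$.

\subsection{A local basis and algebras of local observables}
Let $L\in\N$ be large. One-particle wave functions are sections of a Hermitian line bundle over $\Lambda$ with constant curvature, so that $[p^\mu,p^\nu]=\ii B_{\mu\nu}$. The case $B=0$ is included. Finitely many spin components are allowed and are suppressed in the notation. We work on the fermionic or bosonic Fock space.

By \cite{CM} there is a real $h\in C_c^\infty((-\frac14,\frac54))$ such that the integer translates of $h_k(s)=h(s)\sin(\pi(k+\frac12)s)$, $k\in\N_0$, form an orthonormal basis of $L^2(\R)$. The construction involves only neighbouring intervals. It therefore also works on a circle with a connection, in a parallel gauge. For a \emph{site} $x\in\Z^d/L\Z^d$ let $u_x$ be the unit section near $x$ obtained by parallel transport from $x$ along the directions $d,d-1,\dots,1$. Expanding in one variable after the other, we see that
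\[
\varphi_{x,k}(y)=u_x(y)\prod_{\mu=1}^d h_{k^\mu}(y^\mu-x^\mu),\qquad k\in\N_0^d,
\]
is an orthonormal basis. Let $n_{x,k}$ be its occupation numbers, and define the commuting operators
\begin{equation}\label{ex}
n_x=\sum_kn_{x,k},\qquad e_x=1+n_x^2+\sum_k\jp{k}^2n_{x,k},\qquad \cN_y=\sum_x\jp{x-y}^{-4}e_x .
\end{equation}

For $R\ge1$ let $\A(z,R)$ be the algebra of bounded number-conserving operators that act only on the sites $x$ with $|x-z|\le R$. A \emph{local observable} is either an element of some $\A(z,R)$, or the second quantisation of a one- or two-body differential operator of order at most two with smooth, compactly supported coefficients. Smeared densities of charge, current and energy are examples.

\subsection{Local operators and their truncations}
A number-conserving operator $O$ is \emph{local at $y$} if it acts on a set $X$ of sites within bounded distance of $y$ and if, for some $c$ and all $s\ge0$,
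\[
\|\cN_y^sO\psi\|+\|\cN_y^sO^*\psi\|\lesssim\|\cN_y^{s+c}\psi\| .
\]
These operators form a $*$-algebra. By Lemma~\ref{rules} it contains all few-body differential operators with smooth coefficients supported near $y$. For $K\ge1$ put
\[
O^K=\pi O\pi,\qquad \pi=\prod_{x\in X}\mathbf 1(e_x\le K).
\]
Since $1-\pi\lesssim K^{-m}\cN_y^m$, we have for every $m$
\begin{equation}\label{trunc}
\|O^K\|\lesssim K^c,\qquad\|(O-O^K)\psi\|\lesssim K^{-m}\|\cN_y^{m+c}\psi\| .
\end{equation}
For the first bound it suffices to consider vectors in which the sites outside $X$ are empty.

A smooth partition of unity gives $H_0=\sum_yH_y$ with $H_y$ symmetric and local at $y$. Off-diagonal matrix elements of $V$ do not change when a constant is subtracted. Hence
\[
\hat V:=\sum_jV(t,x_j)=\sum_xV(t,x)\,n_x+\sum_yV_y,
\]
where $V_y$ is symmetric and local at $y$, with bounds that involve only derivatives of $V$. We set
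\[
H_0^K=\sum_yH_y^K,\qquad \hat V^K=\sum_xV(t,x)\,n_x+\sum_yV_y^K,\qquad H^{\eps,K}=H_0^K+\eps\hat V^K .
\]
Up to on-site terms, $H^{\eps,K}$ is a finite-range interaction with terms of norm $\Or(K^C)$.

\subsection{States}
We identify a density matrix $\rho$ with the functional $\tr(\rho\,\cdot)$ and put
\[
M_s(\rho)=\sup_x\rho(e_x^s).
\]
Minkowski's inequality gives $\rho(\cN_y^s)\lesssim M_s(\rho)$ for $s\ge1$. Expectations of commutators with unbounded operators are understood as quadratic forms. By \eqref{trunc},
\begin{equation}\label{swap}
|\rho([H^\eps-H^{\eps,K},A])|\lesssim K^{-m}M_{2m+C}(\rho)^{1/2}R^3\|A\|,\qquad A\in\A(z,R).
\end{equation}

\section{Main results}\label{main}
\subsection{Assumptions}\label{ass}
Let $d\le3$ and let $I$ be an interval. The pair potential $w\in C_c^\infty(\R^d)$ is even, with $w\ge0$ and $w(0)>0$. The potentials $U$ and $V$ are real and smooth on $I\times\Lambda$, and $U$ includes the chemical potential. The field $B$, and the functions $U$ and $\nabla V$ with all their derivatives in $t$ and $x$, are bounded uniformly in $L$. No translation invariance is required.

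\begin{quote}
\textbf{Gap condition for $H_0$.} Let $E(t)$ be the lowest eigenvalue of $H_0(t)$ on Fock space. There are $g>0$ and $\tilde g\ge0$, independent of $L$ and $t$, such that
\[
\sigma\big(H_0(t)-E(t)\big)\subset[0,\tilde g]\cup[\tilde g+g,\infty).
\]
We write $P(t)$ for the spectral projection of the lower part, and $\omega_t=P(t)/\tr P(t)$.
\end{quote}
At fixed $L$ the interaction energy grows quadratically with the particle number. So $H_0(t)$ has compact resolvent, and $P(t)$ is a smooth family of finite rank.

\subsection{Adiabatic theorem and linear response}
\begin{thm}[Adiabatic theorem in the continuum]\label{adi}
Under the assumptions of Section~\ref{ass}, for every $n\in\N$ there is $\delta_n>0$ with the following property. Let $\eps\ge0$, $\eta>0$ and $\delta=\max(\eps,\eta)\le\delta_n$. Then there are bounded, self-adjoint, number-conserving operators $S(t)$, which are sums of quasi-local terms of norm $\Or(\delta^{1/2})$, such that the states
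\[
\Pi_t(A)=\omega_t\big(\ee^{\ii S(t)}A\,\ee^{-\ii S(t)}\big)
\]
satisfy:
\begin{enumerate}
\item They \textbf{follow the time evolution}. If $\ii\eta\,\partial_t\rho_t=[H^\eps(t),\rho_t]$ and $\rho_{t_0}=\Pi_{t_0}$, then for every local observable $A$
\begin{equation}\label{bound}
|\rho_t(A)-\Pi_t(A)|\le C_{n,A}\,\delta^n\qquad\text{whenever }|t-t_0|/\eta\le\delta^{-n}.
\end{equation}
\item They are \textbf{local in time}. For given $\eps$ and $\eta$, the operator $S(t)$ is determined by $U$, $V$ and their time derivatives at $t$. In particular, $\Pi_t$ is constant on every interval on which $U$ and $V$ are constant.
\item They \textbf{reduce to the ground state}. If $\partial_tU$ and $\eps V$ vanish at $t$ with all their time derivatives, then $\Pi_t=\omega_t$.
\end{enumerate}
Neither $\delta_n$ nor $C_{n,A}$ depends on $L$ or on the position of $A$.
\end{thm}

\begin{prop}[Asymptotic expansion of $\Pi_t$]\label{expansion}
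For every local observable $A$ there are homogeneous polynomials $\omega_{j,t}(A)$ of degree $j$ in $(\eps,\eta)$ such that
\[
\Big|\Pi_t(A)-\omega_t(A)-\sum_{j=1}^n\omega_{j,t}(A)\Big|\le C_{n,A}\,\delta^{n+1}.
\]
Their coefficients are independent of $n$ and bounded uniformly in $L$ and $t$. If all time derivatives of $U$ and $V$ vanish at $t$, they do not depend on $\eta$. Moreover $\omega_{1,t}(A)=\tr(P_1A)/\tr P$, where $P_1$ is the solution of
\[
[H_0,P_1]=\ii\eta\dot P-\eps[\hat V,P]
\]
that is off-diagonal with respect to $P$.
\end{prop}

\begin{cor}[Kubo's formula and response to all orders]\label{kubo}
Let $U$ and $V$ be independent of time, and let $\chi$ be smooth with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Let $\rho_t$ be the solution for $H_0+\eps\chi(t)\hat V$ with $\rho_{-1}=\omega$. For every local observable $A$ there are numbers $\sigma_{A,j}$, bounded uniformly in $L$ and independent of $\chi$, $\eps$ and $\eta$, such that for all $n,m\in\N$ and small $\eps$
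\[
\sup_L\ \sup_{\eps^m\le\eta\le\eps^{1/m}}\ \sup_{0\le t\le\eps^{-m}}\Big|\rho_t(A)-\omega(A)-\sum_{j=1}^n\eps^j\sigma_{A,j}\Big|\lesssim\eps^{n+1}.
\]
The first coefficient is
\[
\sigma_{A,1}=-\ii\lim_{\nu\downarrow0}\int_0^\infty\ee^{-\nu s}\,\omega\big([\ee^{\ii sH_0}A\,\ee^{-\ii sH_0},\hat V]\big)\,\dd s .
\]
\end{cor}
\begin{proof}
Here $\delta\le\eps^{1/m}$ and $(t+1)/\eta\le2\eps^{-2m}$. Apply Theorem~\ref{adi} and Proposition~\ref{expansion} at a sufficiently high order. The formula for $\sigma_{A,1}$ follows by solving for $P_1$ in an eigenbasis of $H_0$.
\end{proof}

\begin{cor}[Thermodynamic limit]\label{limit}
Suppose that, along a sequence $L\to\infty$, the data $B,U,V$ are eventually independent of $L$ on each ball around the origin. Suppose also that $\omega_t(A)$ converges for all $t$ and all $A\in\bigcup_R\A(0,R)$. Then $\Pi_t(A)$ and $\rho_t(A)$ converge too, and the limit states satisfy \eqref{bound} for these $A$.
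\end{cor}
This includes a constant electric field, $V(x)=x^1$, in the infinite system.

\subsection{Two a priori estimates}
The following propositions do not use the gap.

\begin{prop}[Local energy of low-lying states]\label{static}
For all $s\in\N$ and $\lambda\ge1$,
\[
\big\|\cN_y^s\,\mathbf 1\big(H_0(t)-E(t)\le\lambda\big)\big\|\lesssim\lambda^s .
\]
\end{prop}

\begin{prop}[Local energy along the evolution]\label{moments}
Let $\ii\eta\,\partial_t\rho_t=[H^\eps(t),\rho_t]$ with $\eps\le1$. Suppose that $\rho_{t_0}$ commutes with the particle number and that $M_s(\rho_{t_0})\lesssim1$ for all $s$. Then, with an absolute constant $C$,
\[
M_s(\rho_t)\lesssim(1+|t-t_0|/\eta)^{Cs}\qquad\text{for all }s\ge1 .
\]
\end{prop}

\section{Proofs of the main results}\label{proofs}
In this section an exponent $C$ is absolute. An exponent $c$ may depend on the order of the expansion, but not on the decay index $m$.

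\subsection{The truncated dynamics}
We use the following form of the Lieb--Robinson bound, see \cite[Section 3]{NSY} and, for fermions, \cite{NSYf}. Let $F(r)$ be $\ee^{-r}(1+r)^{-4}$, or $(1+r)^{-m}$ with $m\ge4$. Consider an even interaction with $\sum_{X\ni x,y}\|\Phi(X)\|\le JF(|x-y|)$, together with arbitrary on-site terms. If $A$ is supported in $X$, then dropping all terms that reach further than $r$ from $X$ changes its evolution over a time $s$ by at most
\begin{equation}\label{LR}
\mathrm{const}\cdot\|A\|\,|X|\,\ee^{\mathrm{const}\cdot J|s|}\sum_{|y|>r}F(|y|).
\end{equation}
The constants do not depend on the on-site Hilbert spaces.

Let $\mathfrak U^K_{t,t_0}$ be the Heisenberg evolution of $H^{\eps,K}/\eta$, and let $T=1+|t-t_0|/\eta$. For $A\in\A(z,R)$, \eqref{LR} gives a telescoping decomposition
\begin{equation}\label{tele}
\mathfrak U^K_{t,t_0}A=\sum_{j\ge1}A_j,\qquad A_j\in\A(z,j\varrho),\qquad\|A_j\|\lesssim\varrho^3j^{-m}\|A\|,
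\end{equation}
with $\varrho\lesssim R+K^CT$.

A path of states $\rho_t$ has \emph{defect} $r$ for a generator $G(t)$ if
\[
\big|\eta\,\partial_t\rho_t(A)-\rho_t(\ii[G(t),A])\big|\le rR^6\|A\|\qquad\text{for all }z,\ R\text{ and }A\in\A(z,R).
\]

\begin{lem}[Comparison with the truncated dynamics]\label{compare}
If $\rho$ has defect $r$ for $H^{\eps,K}$ between $t_0$ and $t$, then
\[
|\rho_t(A)-\rho_{t_0}(\mathfrak U^K_{t,t_0}A)|\lesssim r\,(KRT)^C\|A\|,\qquad A\in\A(z,R).
\]
\end{lem}
\begin{proof}
Differentiate $s\mapsto\rho_s(\mathfrak U^K_{t,s}A)$ and insert \eqref{tele}.
\end{proof}

A sum $Z=\sum_xZ_x$ of number-conserving operators is \emph{$K$-local} if, for some $c$ and all $m$,
\[
\|Z_x\|\lesssim K^c,\qquad\operatorname{dist}\big(Z_x,\A(x,r)\big)\lesssim K^c(K^c/r)^m .
\]
On a lattice of blocks of side $K^c$, this is an interaction with super-polynomial decay and strength $\Or(K^{4c})$. We shall use three consequences. Commutators of $K$-local sums are $K$-local. A $j$-fold commutator of such sums with a fixed $A\in\A(z,R)$ has norm $\Or(K^{4cj})$. Finally, if $S/\delta$ is self-adjoint and $K$-local and $\delta K^{4c}\le1$, then by \eqref{LR} the operators $\ee^{\ii uS}A\ee^{-\ii uS}$, $|u|\le1$,ics have a decomposition as in \eqref{tele} with $\varrho\lesssim R+K^c$.

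\subsection{Removing the cutoff on low-lying states}
Fix $t$. Let $\tau_s$ and $\tau_s^K$ be the Heisenberg groups of $H_0=H_0(t)$ and $H_0^K(t)$. A family of vectors is \emph{tame} if $\|(H_0-E)^m\psi\|\lesssim1$ for all $m\ge0$. Unit vectors in $\operatorname{ran}P$ are tame. By Proposition~\ref{static} and a dyadic decomposition of the spectrum, t 
tame vectors satisfy $\|\cN_y^s\psi\|\lesssim1$ for all $s$ and $y$.

Tameness is preserved by $\ee^{\ii sH_0}$, uniformly in $s$. It is also preserved by every local operator $O$, because
\[
(H_0-E)^mO=\sum_j\tbinom mj\ad_{H_0}^j(O)\,(H_0-E)^{m-j}
\]
and each $\ad_{H_0}^j(O)$ is local.

\begin{lem}[Evolved local operators on tame vectors]\label{key}
If $O$ is local and $\psi$ is tame, then for all $m$, $s$ and $K$
\[
\big\|\big(\tau_s^K(O^K)-\tau_s(O)\big)\psi\big\|\lesssim\jp{s}^CK^{-m}.
\]
\end{lem}
\begin{proof}
By \eqref{swap}, the vector state of $\ee^{-\ii sH_0}\psi$ has defect $\Or(K^{-\infty})$ for $H_0^K$, with $\eta=1$. Lemma~\ref{compare} and polarisation give, for tame $\phi$ and $\psi$,
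\[
\jp{\phi,\tau_s^K(A)\psi}=\jp{\phi,\tau_s(A)\psi}+\jp s^C\Or(K^{-\infty}),\qquad A\in\{O^K,(O^K)^*O^K\}.
\]
By \eqref{trunc} we may replace $O^K$ by $O$ on the right. Now expand the square of the norm in the statement, and use this formula with $\phi=\psi$ and with the tame vector $\phi=\tau_s(O)\psi$. The leading terms cancel.
\end{proof}

We next recall the inverse Liouvillian of \cite{HW,BMNS}. Let $f$ be a real, even Schwartz function with integral one and Fourier transform supported in $(-g,g)$. Let $W(s)=\mathbf 1(s>0)-\int_{-\infty}^sf$, and put
\[
\F(X)=\int f(s)\tau_s(X)\,\dd s,\qquad \I(X)=\int W(s)\tau_s(X)\,\dd s,\qquad \D=\eta\,\partial_t+\ii\eps[\hat V,\,\cdot\,].
\]
The versions with superscript $K$ use $\tau^K$ and $\hat V^K$. With or without this superscript,
\begin{align}
\ii[\I(X),H_0]&=X-\F(X),\label{inv}\\
\D\tau_s(X)&=\tau_s(\D X)+\ii\int_0^s[\tau_u(\D H_0),\tau_s(X)]\,\dd u.\label{duh}
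\end{align}
The gap enters only through two identities for untruncated operators:
\begin{equation}\label{gap}
[\F(X),P]=0,\qquad \D P=\ii[\I(\D H_0),P].
\end{equation}
The first holds because $\F$ annihilates off-diagonal operators. For the second, apply $\I$ to $[\D H_0,P]=[\D P,H_0]$ and use \eqref{inv}, noting that $\D P$ is off-diagonal.

A \emph{word of degree $j$} is a finite linear combination of expressions $Z=\sum_{y_1}Z_{y_1}$ with
\begin{equation}\label{word}
Z_{y_1}=\int\dd\mu(s)\sum_{y_2,\dots,y_r}\mathrm{Com}\big(\tau_{s_1}(\D^{j_1}H_{y_1}),\dots,\tau_{s_r}(\D^{j_r}H_{y_r})\big).
\end{equation}
Here $\mathrm{Com}$ is an iterated commutator, $j_i\ge1$, $\sum j_i=j$, and $\mu$ is a fixed complex measure on $\R^r$ with all moments finite. The truncated word $Z^K$ is obtained by putting the superscript $K$ on $\tau$, $\D$ and $H_y$. Words are closed under adjoints, commutators, $\F$, $\I$ and, by \eqref{duh}, under $\D$. These operations are given by the same formulas with and without truncation.

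\begin{lem}[Truncated words]\label{words}
Let $Z$ be a word of degree $j$, and let $m\in\N$.
\begin{enumerate}
\item[(a)] The sum $\delta^{-j}Z^K$ is $K$-local.
\item[(b)] If $\psi$ is tame, so is $\delta^{-j}Z_x\psi$, and $\|(Z_x^K-Z_x)\psi\|\lesssim\delta^jK^{-m}$.
\item[(c)] For $A\in\A(z,R)$ we have $|\omega_t([Z^K-Z,A])|\lesssim\delta^jK^{-m}R^3\|A\|$.
\item[(d)] Let $Z^{(1)},\dots,Z^{(r)}$ be words of total degree $j$, and let $A$ be a local observable. Truncating all words, and also $A$ if it is unbounded, changes $\omega_t([Z^{(1)},\dots,[Z^{(r)},A]\dots])$ by $\Or(\delta^jK^{-m})$.
\end{enumerate}
\end{lem}
\begin{proof}
In a commutator with an operator local at $y$, we may replace $\sum_xV(x)n_x$ by $\sum_x(V(x)-V(y))n_x$, summed over its support. This commutator also commutes with truncation. So $\delta^{-j}\D^jH_y$ is a finite sum of products of operators local at $y$, and its truncated version is obtained by truncating each factor.

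Let $\delta^j\Xi(s,y)$ be the integrand of \eqref{word}, and let $a=1+\max_i|y_i-y_1|$. By \eqref{tele}, the $i$th entry of $\Xi^K$ is localised within distance $K^C\jp s$ of $y_i$, with rapidly decaying tails. This proves (a), and it gives
\begin{equation}\label{far}
\|\Xi^K(s,y)\|\lesssim K^c\jp s^c\big(K^C\jp s/a\big)^m .
\end{equation}
On the other hand, $\Xi^K$ is a sum of products of operators $\tau^K_{s_i}(O^K)$. Replace the factors by $\tau_{s_i}(O)$ one at a time, starting from the right. Each replacement acts on a tame vector, and the factors to its left have norm $\Or(K^c)$. Lemma~\ref{key} therefore gives
\begin{equation}\label{near}
\|(\Xi^K-\Xi)(s,y)\psi\|\lesssim\jp s^CK^{-m}.
\end{equation}
Both estimates hold for every $K$. Taking $K=a^{1/(2C)}$ shows that $\|\Xi(s,y)\psi\|\lesssim\jp s^{m'}a^{-m}$ for every $m$ and some $m'$. Since $\Xi(s,y)\psi$ is uniformly tame, interpolation gives the same decay after applying any power of $H_0-E$. Hence $\delta^{-j}Z_x\psi$ is tame. The estimate in (b) follows by using \eqref{near} for $a\le K^{2C}$ and the two decay bounds for larger $a$.

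For (c), use (b) for the terms with $|x-z|\le2R+K^{2c}$. The remaining terms of $Z^K$ are controlled by (a). For the remaining terms of $Z$, apply (a) and (b) with the cutoff $|x-z|^{1/(2c)}$. This gives $|\omega_t([Z_x,A])|\lesssim\delta^j|x-z|^{-m}\|A\|$.

Part (d) follows in the same way. If all positions lie within $K^{2c}$ of $A$, we replace the factors one at a time, starting from the two vectors in $\operatorname{ran}P$. Otherwise we use (a), with the cutoff $K$ for the truncated term and with a small power of the largest distance for the untruncated term.
\end{proof}

\subsection{Construction of the super-adiabatic states}
For $S=\sum_{j\ge1}S_j$, with $S_j$ of degree $j$, consider the formal series
\begin{equation}\label{series}
\I(\D H_0)+\int_0^1\ee^{\ii u\ad_S}\big(\ii[S,H_0]-\D S\big)\,\dd u .
\end{equation}
Its part of degree $j$ is $\ii[S_j,H_0]+Y_j$. Here $Y_1=\I(\D H_0)$, and for $j>1$ the term $Y_j$ is a combination of iterated commutators of $S_l$, $\D S_l$ and $\ii[S_l,H_0]$ with $l<j$. We define
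\[
S_j=-\I(Y_j),\qquad\text{so that}\qquad \ii[S_j,H_0]+Y_j=\F(Y_j)
\]
by \eqref{inv}. By induction, all $Y_j$ and $S_j$ are symmetric words.

Fix an order $N\ge n$, and put
\[
K=\delta^{-a},\qquad S=\sum_{j=1}^NS_j^K,\qquad \beta_t=\ee^{\ii\ad_{S(t)}},\qquad\Pi_t=\omega_t\circ\beta_t .
\]
We choose $a=a(N)>0$ so small that $K^{6c}\le\delta^{-1/2}$ for the finitely many exponents $c$ that occur at order $N$. An error $\Or(K^{-\infty})$ is then $\Or(\delta^{\infty})$. Properties 2 and 3 of Theorem~\ref{adi} hold by construction.

\begin{proof}[Proof of Proposition~\ref{expansion}]
Let $\omega^K_{j,t}(A)$ be the part of degree $j$ in the Taylor series of $\omega_t(\beta_tA)$. For bounded local $A$ and every $J$, Taylor's formula and Lemma~\ref{words}(a) give
\begin{equation}\label{taylor}
\Pi_t(A)=\sum_{j\le J}\omega_{j,t}^K(A)+\Or(\delta^{J/2})\|A\| .
\end{equation}
We first deduce that
\begin{equation}\label{regular}
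M_s(\Pi_t)\lesssim1\qquad\text{for all }s.
\end{equation}
Take $A=\mathbf 1(e_x>\lambda)$ with $\lambda\ge1$. If $\lambda\ge K$, then $A$ commutes with $S$, so $\Pi_t(A)=\omega_t(A)=\Or(\lambda^{-\infty})$. Now let $\lambda<K$. Up to $\Or(K^{-\infty})$, the number $\omega_{j,t}^K(A)$ is a sum of $\Or(K^{6cj})$ terms. By Lemma~\ref{words}(b), each is $\delta^j$ times an average of matrix elements of $A$ between tame vectors. These matrix elements are $\Or(\lambda^{-\infty})$. As $J$ is arbitrary, $\Pi_t(A)=\Or(\lambda^{-\infty})$, which proves \eqref{regular}.

By \eqref{regular} and \eqref{trunc}, an unbounded local observable $A$ can be replaced by $A^K$ at a cost $\Or(\delta^\infty)$. Let $\omega_{j,t}(A)$ be the Taylor coefficient formed with untruncated words. Lemma~\ref{words}(d) with cutoff $1$ shows that it is $\Or(\delta^j)$. With cutoff $K$, it shows that the truncated coefficient differs from it by $\Or(\delta^\infty)$. The expansion now follows from \eqref{taylor} with $J$ large. Finally,
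\[
P_1=-\ii[S_1,P]=\I(\D P)
\]
by \eqref{gap}, and \eqref{inv} gives the stated equation for $P_1$.
\end{proof}

\begin{lem}[Approximate equation of motion]\label{defect}
For every $K'\ge K$, the path $\Pi_t$ has defect $\Or(\delta^N)$ for $H^{\eps,K'}$.
\end{lem}
\begin{proof}
By \eqref{gap}, $\eta\,\partial_t\omega_t(A)=\omega_t(\ii[G,A])$ holds exactly for
\[
G=H_0+\eps\hat V-\I(\D H_0)+\sum_{j=1}^N\F(Y_j).
\]
Let $G^K$ be the truncated version of $G$. By \eqref{swap} and Lemma~\ref{words}(c), the same equation holds for $G^K$ up to $\Or(\delta^\infty)R^3\|A\|$. Apply this to the terms of the decomposition \eqref{tele} of $\beta_tA$. We obtain
\[
\eta\,\partial_t\Pi_t(A)-\Pi_t(\ii[H^{\eps,K},A])=-\omega_t(\ii[\mathcal R,\beta_tA])+\Or(\delta^\infty)R^6\|A\|,
\]
where
\[
\mathcal R=\beta_t(H^{\eps,K})-\int_0^1\ee^{\ii u\ad_S}(\eta\dot S)\,\dd u-G^K .
\]
This is the truncated version of \eqref{series} minus $\sum_{j\le N}\F^K(Y_j^K)$. So its terms of degree at most $N$ vanish. By Taylor's formula, $\mathcal R$ is a finite sum of averages of $\ee^{\ii u\ad_S}Z^K$, $0\le u\le1$, with words $Z$ of degree at least $N+1$. For each of them
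\[
\big\|[\ee^{\ii u\ad_S}Z^K,\beta_tA]\big\|=\big\|[Z^K,\ee^{\ii(1-u)\ad_S}A]\big\|\lesssim\delta^{N+1}K^cR^6\|A\| .
\]
This proves the claim for $K'=K$. The general case follows from \eqref{swap} and \eqref{regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{adi}]
Here $T\le2\delta^{-n}$. By \eqref{regular}, Proposition~\ref{moments} applies to $\rho_t$. Choose $K'=\delta^{-C_0n}$ with a sufficiently large absolute $C_0$. Then \eqref{swap} shows that $\rho_t$ has defect $\Or(K'^{-\infty})$ for $H^{\eps,K'}$. Both $\rho_t$ and $\Pi_t$ start from $\Pi_{t_0}$, so Lemmas~\ref{compare} and~\ref{defect} give
\[
|\rho_t(A)-\Pi_t(A)|\lesssim\delta^N(K'RT)^C\|A\|,\qquad A\in\A(z,R).
\]
An unbounded local observable can be replaced in both states by $A^{K'}$, with error $\Or(\delta^\infty)$, and $\|A^{K'}\|\lesssim K'^C$. The exponents $C$ and $C_0$ do not depend on $N$. Taking $N$ to be a large multiple of $n$ proves \eqref{bound}.
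\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
Fix $\eps$ and $\eta$. At fixed cutoff, \eqref{LR} shows that $\tau^K$, the local terms of $S$, the maps $\beta_t$ and the evolution $\mathfrak U^{K'}$ converge in norm on bounded local observables as $L\to\infty$, just as in \cite{HT1}. Thus $\Pi_t(A)$ and $\Pi_{t_0}(\mathfrak U^{K'}_{t,t_0}A)$ converge. By Proposition~\ref{moments}, \eqref{swap} and Lemma~\ref{compare}, the latter tends to $\rho_t(A)$ as $K'\to\infty$, uniformly in $L$.
\end{proof}

\appendix
\section{A calculus for operators in the local basis}\label{calc}
An $N$-particle vector is a function of configurations $\alpha=(\alpha_1,\dots,\alpha_N)$, where each $\alpha_j$ is a mode $(x,k)$. Put $|\alpha-\beta|=\sum_j|\alpha_j-\beta_j|$. Functions of $\alpha$, such as those in \eqref{ex}, are identified with multiplication operators. An operator $O$ has \emph{order} $F\ge0$ if for every $m$
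\[
\sum_\beta\big(|O(\alpha,\beta)|+|O(\beta,\alpha)|\big)\jp{\alpha-\beta}^m\lesssim F(\alpha).
\]
A function $F>0$ \emph{varies at rate} $\zeta\le1$ if $|F(\beta)-F(\alpha)|\lesssim\zeta\jp{\alpha-\beta}^cF(\alpha)$ for some $c$. It is \emph{temperate} if this holds with $\zeta=1$. Sums, products and real powers inherit these properties.

A \emph{symbol} is a polynomial in the momenta whose coefficients are smooth functions of the positions. Its magnetic Weyl quantisation is denoted by $\Op$. In a local linear gauge this is the ordinary Weyl quantisation.

\begin{lem}[Rules for orders]\label{rules}
Let $O_1,O_2$ have orders $F_1,F_2$, and let $F_1,F_2$ and $F$ be temperate.
\begin{enumerate}
\item[(a)] $O_1O_2$ has order $F_1F_2$. Moreover $|\jp{\psi,O_1\psi}|\lesssim\jp{\psi,F_1\psi}$ and $\|FO_1\psi\|\lesssim\|FF_1\psi\|$.
\item[(b)] If $F$ varies at rate $\zeta$, then $FO_1-F^{1/2}O_1F^{1/2}$ has order $\zeta FF_1$.
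\item[(c)] The quantisation of $\sum c(x_{j_1},\dots,x_{j_r})\,p_{j_1}^{\nu_1}\cdots p_{j_r}^{\nu_r}$, summed over distinct particles, has order $\sum\bar c\,\prod_i\jp{k_{j_i}}^{|\nu_i|}$. Here $\bar c$ dominates $c$ and each of its derivatives near the sites of these particles.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (a) and (b) follow from the definitions and Schur's test. For (c), matrix elements vanish unless each particle stays at its site or moves to an adjacent one. The functions $\varphi_{x,k}$ are smooth bumps times sines, so integration by parts gives rapid decay in each $k_j-k_j'$.
\end{proof}

Each application of the Poisson bidifferential operator deletes at least one momentum factor. Moyal's formula, which terminates for our symbols, thus gives two rules.
\begin{enumerate}
\item[(W1)] The symbol of $\ii[H,\Op\sigma]$ is the derivative $\dot\sigma$ along the classical flow, plus corrections. In a correction, at least three momenta are deleted from $\sigma$, and the result is multiplied by a derivative of the potential energy in the corresponding positions.
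\item[(W2)] If $f$ is a real symbol and $c\ge0$ depends only on positions, then $\Op(cf^2)$ equals $\Op(f)\,c\,\Op(f)\ge0$ plus corrections. In a correction, at least two momenta are deleted from the expanded product $cf^2$, and coefficients may be differentiated.
\end{enumerate}
In (W2) the first-order term is absent because the operator is symmetric.

Let $\theta>0$ be a smooth weight on $\Lambda$ with $|\partial^\nu\theta|\lesssim\theta$ and $\theta(x)\lesssim\jp{x-y}^c\theta(y)$. Write $\theta_j=\theta(x_j)$ and $w_{jl}=w(x_j-x_l)$, and put
\[
\cN_\theta=\sum_x\theta(x)e_x,\qquad \E_\theta=\sum_x\theta(x)+\sum_j(p_j\cdot\theta_jp_j+\theta_j)+\tfrac12\sum_{j\ne l}\theta_jw_{jl}.
\]

\begin{lem}[Local energy in the basis]\label{coercive}
The function $\cN_\theta$ is temperate, $\E_\theta$ has order $\cN_\theta$, and $\cN_\theta\lesssim\E_\theta$. Moreover, for every $m$,
\begin{equation}\label{sobolev}
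\sum_{x,k}\theta(x)\jp k^{2m}n_{x,k}\lesssim\sum_j\Big(\theta_j+\sum_{|\nu|=m}(p_j^\nu)^*\theta_j\,p_j^\nu\Big).
\end{equation}
\end{lem}
\begin{proof}
The first claim is immediate, and the second follows from Lemma~\ref{rules}(c). Let $Q_x=x+[-1,2]^d$. By Parseval's identity, $\sum_k\jp k^{2m}|\jp{\varphi_{x,k},f}|^2$ is bounded by a multiple of the squared covariant $H^m(Q_x)$ norm of $f$. Interpolating the intermediate derivatives and summing over $x$ gives \eqref{sobolev}.

Let $n(Q_x)$ be the number of particles in $Q_x$. It commutes with $n_x$, and $n_x\le n(Q_x)$. Divide $Q_x$ into cubes so small that $w_{jl}\ge w(0)/2$ for particles in the same cube. Then
\begin{equation}\label{super}
n(Q_x)^2\lesssim n(Q_x)+\sum_{j\ne l:\ x_j,x_l\in Q_x}w_{jl}.
\end{equation}
Together with \eqref{sobolev} for $m=1$, this proves $\cN_\theta\lesssim\E_\theta$.
\end{proof}

\section{Local energy of low-lying states}\label{low}
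\begin{proof}[Proof of Proposition~\ref{static}]
Let $\theta\le\frac12$ be a weight as above, and let $\chi=(1-\theta)^{1/2}$. Given a state, remove each particle with probability $\theta(x_j)$. Precisely, apply the second quantisation of the isometry $f\mapsto\chi f\oplus\theta^{1/2}f$ and trace out the second Fock space, cf.\ \cite{Lew}. The one- and two-body density matrices are then conjugated by $\chi$ and $\chi\otimes\chi$. The new state has energy at least $E$. Since
\[
\chi p^2\chi=p\cdot(1-\theta)p-\chi\Delta\chi,\qquad1-\chi_j^2\chi_l^2\ge\tfrac12(\theta_j+\theta_l),
\]
we obtain $\E_\theta\le H_0-E+C\sum_j\theta_j+\sum_x\theta(x)$. Further, $\sum_j\theta_j\lesssim\sum_x\theta(x)n_x$, which is at most a small multiple of $\cN_\theta$ plus $C\sum_x\theta(x)$. Lemma~\ref{coercive} yields
\begin{equation}\label{first}
\cN_\theta\lesssim H_0-E+\sum_x\theta(x).
\end{equation}

For $\ell\ge1$ choose weights $\theta_z\asymp(1+|\cdot-z|/\ell)^{-4}$ with $|\nabla\theta_z|\lesssim\theta_z/\ell$, and put $F_z=\ell^3+\cN_{\theta_z}$. Until $\ell$ is fixed, no constant depends on it. Divide $\Lambda$ into blocks of side comparable to $\min(\ell,L)$, labelled by their centres $b$, and group $H_0=\sum_bH_{(b)}$ accordingly. Then $H_{(b)}$ has order $F_b$. It moves at most two particles, each by at most one site in every direction. So whenever $H_{(b)}(\alpha,\beta)\ne0$,
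\[
|F_z(\beta)-F_z(\alpha)|\lesssim\jp{\alpha-\beta}^C\theta_z(b)\big(F_b/\ell+F_b^{1/2}\big)\lesssim\jp{\alpha-\beta}^C\theta_z(b)F_b/\ell .
\]
Hence $[F_z^s,[H_0,F_z^s]]$ has order $\ell^{-2}F_z^{2s-2}\sum_b\theta_z(b)^2F_b^3$.

Let $\mathsf M^{2s+1}$ be the supremum of $\jp{\psi,F_z^{2s+1}\psi}$ over $z$ and over unit vectors $\psi$ in the range of $\mathbf 1(H_0-E\le\lambda)$. It is finite, since this range is spanned by finitely many smooth functions. We use the identity
\[
\jp{F_z^s\psi,(H_0-E)F_z^s\psi}=\re\jp{F_z^s\psi,F_z^s(H_0-E)\psi}+\tfrac12\jp{\psi,[F_z^s,[H_0,F_z^s]]\psi}.
\]
The vector $(H_0-E)\psi$ lies in the same range and has norm at most $\lambda$. Also $\sum_b\theta_z(b)^2\lesssim1$. By \eqref{first} and H\"older's inequality for the commuting operators $F_b$,
\[
\mathsf M^{2s+1}\lesssim(\lambda+\ell^3)\mathsf M^{2s}+\ell^{-2}\mathsf M^{2s+1}.
\]
Fixing $\ell$ large, depending on $s$, gives $\mathsf M\lesssim\lambda$. Finally $\cN_z\lesssim F_z$.
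\end{proof}

\section{Local energy along the evolution}\label{dyn}
Here we prove Proposition~\ref{moments}. We use microscopic time, starting at $0$. The Hamiltonian is $H=\sum_j(p_j^2+u(t,x_j))+\sum_{j<l}w_{jl}$, where all spatial derivatives of $u$ of positive order are bounded. We treat $t\ge0$. For $t\le0$ one reverses the signs of $H$ and of the functional $Q$ below.

Put $\kappa=10^{-4}$. We claim that for every site $z$, every $M$ and all sufficiently large $\ell$,
\begin{equation}\label{claim}
\rho_t\big(\mathbf 1(e_z>\ell^4)\big)\lesssim\ell^{1-M},\qquad0\le t\le\ell^\kappa .
\end{equation}
Integrating these tail bounds gives $M_s(\rho_t)\lesssim\jp t^{4s/\kappa}$, which is the proposition.

Suppose first that $\ell\le L$. Choose a smooth function $R(x)\asymp\ell+|x-z|$ with bounded derivatives, and an integer $m$ with $2m\kappa\ge M+5$. Set
\[
\theta=R^{-3-4\kappa},\quad Y=1+\cN_\theta,\quad b=R^{-2m(1-\kappa)},\quad \Gamma=\ell^{-M}+\sum_{x,k}b(x)\jp k^{2m}n_{x,k}.
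\]
Every occupied mode satisfies
\begin{equation}\label{speed}
\jp k\le R(x)^{1-\kappa}\,\Gamma^{1/(2m)} .
\end{equation}
The function $Y$ varies at rate $\ell^{-1}$, since $\theta(e_x/R+e_x^{1/2})\lesssim Y/\ell$. The function $\Gamma$ varies at rate $\ell^{-1/2}$. Indeed, for $\jp k\ge\ell^{1/2}$ the relative increments of $b\jp k^{2m}$ are of this size, and for smaller $k$ we have $b\jp k^{2m}\lesssim\ell^{-M-1}$.

The initial state is a mixture of smooth vectors $\psi_0$ with fixed particle number. Let $\psi_t$ be their true evolution, and let $\phi_t$ solve the damped equation
\[
\partial_t\phi_t=-(\ii H+\Gamma)\phi_t,\qquad\phi_0=\psi_0 .
\]
At fixed $L$ and particle number, $H$ is of lower order than $\Gamma$. So this evolution is well defined, contractive, and preserves smoothness. Let $\mathbb E_t$ be the expectation in $\phi_t$, averaged over the mixture. For symmetric $O$,
\begin{equation}\label{eom}
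\partial_t\,\mathbb E_tO=\mathbb E_t\,\ii[H,O]-2\re\mathbb E_t\,\Gamma O .
\end{equation}

\subsection{Moments of the weighted energy}
We show that for every $s$, if $\ell$ is large,
\begin{equation}\label{Ymom}
\mathbb E_tY^s\lesssim1,\qquad0\le t\le\ell^\kappa .
\end{equation}
Let $\E=1+\E_\theta$. Lemmas~\ref{rules}(b) and~\ref{coercive} give $\re\jp{Y^{2a+1}\psi,\E\psi}\gtrsim\|Y^{a+1}\psi\|^2$. Hence $\|Y^{a+1}\psi\|\lesssim\|Y^a\E\psi\|$, and by iteration $Y^{2s}\lesssim\E^{2s}$. Also $\E^{2s}$ has order $Y^{2s}$. Another application of Lemma~\ref{rules}(b) gives
\[
\re\mathbb E_t\,\Gamma\E^{2s}\gtrsim\mathbb E_t\,\Gamma Y^{2s}.
\]
With $\Phi_j=\sum_{l\ne j}w_{jl}$, the symbol of $\ii[H,\E]$ is
\[
\sum_jp_j\cdot\Big((2|p_j|^2+2+\Phi_j)\nabla\theta_j+\tfrac12\nabla\Delta\theta_j-2\theta_j\nabla u_j\Big)+\sum_{j\ne l}(\theta_l-\theta_j)\nabla w_{jl}\cdot p_j .
\]
The term with $u$ has order $\sum_x\theta e_x^{3/4}\le(\sum_x\theta)^{1/4}Y\lesssim\ell^{-\kappa}Y$. All other terms contain a derivative or difference of $\theta$, which is $\Or(\theta/R)$. By \eqref{speed} they have order $\ell^{-\kappa}Y(1+\Gamma)$. So $\ii[H,\E^{2s}]$ has order $\ell^{-\kappa}Y^{2s}(1+\Gamma)$. In \eqref{eom} the damping absorbs the part containing $\Gamma$, and
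\[
\partial_t\,\mathbb E_t\E^{2s}\lesssim\ell^{-\kappa}\,\mathbb E_t\E^{2s}.
\]
Gronwall's lemma proves \eqref{Ymom}.

The event $e_z>\ell^4$ forces $Y\gtrsim\ell^{1/2}$. To prove \eqref{claim}, it thus remains to show that $\phi_t$ is close to $\psi_t$.

If $\ell>L$, we take instead $R\equiv\ell$ and $\Gamma=0$. Then only the term with $u$ is present, and $\phi_t=\psi_t$. In that case the argument above already proves \eqref{claim}.

\subsection{Power counting}
Every symbol below is a sum over a distinguished particle $i$ of terms with a factor $b_i$. These terms involve only particles within distance $C\sqrt{R_i}$ of $x_i$. We estimate their orders by Lemma~\ref{rules}(c).

Call $i$ \emph{bad} in a given configuration if $Y>R_i^\kappa$. If there is a bad particle, then $Y\gtrsim\ell^\kappa$. Moreover $R_i$, the number of bad particles and the energies near them are all bounded by powers of $Y$. So the total contribution of bad particles to any order below is at most a constant times $\ell^{-\kappa}Z$, where
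\[
Z=\ell^{-M}Y^{s_0}
\]
and $s_0$ is large, depending on $M$ and $m$. We call a symbol \emph{admissible} if its quantisation has order $\ell^{-\kappa}(\Gamma+Z)(1+\Gamma)$.

Now let $i$ not be bad, and write $R=R_i$. The sum of $e_x$ over the relevant ball is $\Or(R^{3+5\kappa})$, and the ball has $\Or(R^{3/2})$ sites. Let $\nu_j$ be the number of particles within a fixed distance of $j$. Up to factors $R^{7\kappa}$, the Cauchy--Schwarz inequality gives, for particles in the ball,
\begin{equation}\label{count}
\begin{gathered}
\sum_j\big(\jp{k_j}^2+\nu_j\big)\lesssim R^3,\qquad \jp{k_j}+\nu_j\lesssim R^{3/2},\qquad\sum_j1\lesssim R^{9/4},\\
\sum_j\nu_j\jp{k_j}\lesssim R^{15/4},\qquad\sum_{j\text{ near }i}\jp{k_j}\lesssim R^{9/4}.
\end{gathered}
\end{equation}
This is where $d\le3$ is essential. Put $\gamma_i=b_i\jp{k_i}^{2m}+R_i^{-2m\kappa}$, so that $\sum_i\gamma_i\lesssim\Gamma+Z$. Distinguishing whether $\jp{k_i}\ge R^{1-2\kappa}$, we find
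\begin{equation}\label{drop}
b_i\jp{k_i}^{2m-r}\lesssim R^{-r(1-2\kappa)}\gamma_i,\qquad0\le r\le2m .
\end{equation}
A term has \emph{size} $R^a$ if its contribution is $\Or(R^{a+100\kappa}\gamma_i(1+\Gamma))$. Terms of size $R^{-1/20}$ are admissible. By \eqref{speed} and \eqref{drop}, each extra momentum costs at most a factor $R$, and each missing $p_i$ gains a factor $R^{-1}$.

\subsection{The energy of a single particle}
Consider the symbol
\[
G=\sum_ib_i\big(|p_i|^2+\Phi_i\big)^m .
\]
By \eqref{count} and \eqref{drop}, replacing a factor $|p_i|^2$ by $\Phi_i$ gains $R^{-1/2+11\kappa}$. Along the classical flow, the derivative of $|p_i|^2+\Phi_i$ is $-2p_i\cdot\nabla u_i-2\sum_{j\ne i}\nabla w_{ij}\cdot p_j$. The following parts of $\ii[H,\Op G]$ are admissible.
\begin{itemize}
\item The term with $p_i\cdot\nabla b_i$ contributes $\Or(R^{-\kappa}\gamma_i(1+\Gamma))$, by \eqref{speed}.
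\item The term with $\nabla u_i$ has size $R^{-1}$.
\item The terms with $\nabla w_{ij}\cdot p_j$ and at least one factor $\Phi_i$ have size $R^{-2-1/2+9/4}$.
\item The corrections in (W1) have size $R^{-3+3/2}$.
\end{itemize}
What remains is $-2m\sum_{i\ne j}b_i|p_i|^{2m-2}\nabla w_{ij}\cdot p_j$. We symmetrise in $i$ and $j$. Since $b_i-b_j=\Or(b_i/R)$, the error has size $R^{-2+3/2}$, and we are left with
\begin{equation}\label{X}
X=-m\sum_{i\ne j}b_i\nabla w_{ij}\cdot\big(|p_i|^{2m-2}p_j-|p_j|^{2m-2}p_i\big).
\end{equation}
This term is too large to be estimated directly.

\subsection{A Morawetz functional}
Write $\sigma\succeq\sigma'$ if $\sigma-\sigma'$ is the sum of an admissible symbol and of terms $cf^2$ with $c\ge0$ whose corrections in (W2) are admissible.

Let $x_{ij}=x_i-x_j$ and $p_{ij}=p_i-p_j$. Fix $0\le\vartheta\in C_c^\infty(\R^d)$ with $\vartheta=1$ near $0$. With $\lambda_i=R_i^{-5/2-1/20}$, put
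\[
A_{ij}^\mu=\lambda_ib_i\,\vartheta\big(x_{ij}/\sqrt{R_i}\big)\arctan x_{ij}^\mu,\qquad a_{ij}^\mu=\frac{\lambda_ib_i\,\vartheta(x_{ij}/\sqrt{R_i})}{1+(x_{ij}^\mu)^2},\qquad\Phi_j^i=\sum_{l\ne i,j}w_{jl}.
\]
These are well defined on the torus because $R\lesssim L$ and $\ell$ is large. Define
\[
Q=\sum_{i\ne j}\sum_\mu|p_i|^{2m-2}A_{ij}^\mu\Big(|p_j|^2p_{ij}^\mu+\tfrac12\Phi_j^i\,p_i^\mu\Big).
\]
Let $\zeta_{ij}\ge0$ be a smooth, even, compactly supported function of $x_{ij}$ that equals $1$ on the support of $w_{ij}$. We claim that, for some $c_0>0$, the symbol of $\ii[H,\Op Q]$ is $\succeq c_0\mathcal P$, where
\begin{equation}\label{P}
\mathcal P=\sum_{i\ne j}\lambda_ib_i\zeta_{ij}|p_i|^{2m-2}\big(|p_j|^2|p_{ij}|^2+\Phi_j^i|p_i|^2\big).
\end{equation}

The common prefactor $\lambda_ib_i|p_i|^{2m-2}$ has size $R^{-9/2-1/20}$. A term is therefore admissible if the remaining factor is at most $R^{9/2}$. By \eqref{count}, this holds for the following contributions.
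\begin{itemize}
\item Derivatives of $\lambda_ib_i\vartheta$ give $R^{-1/2}\cdot R\cdot R^3\cdot R$.
\item The external and Lorentz forces give $R^4$.
\item The pair forces on $i$ give $\nu_iR^3\lesssim R^{9/2}$.
\item The pair forces on $j$, acting on $|p_j|^2p_j^\mu$, give $\sum_j\nu_j\jp{k_j}^2\lesssim R^{9/2}$.
\item The force of $i$ on $j$, acting on $|p_j|^2p_i^\mu$, gives $R^{9/4}\cdot R$.
\item The corrections in (W1) give $R^{3/2}\cdot R^3$.
\end{itemize}
Three contributions remain. They come from the derivative of the arctangent, from the derivative of $\Phi_j^i$, and from the forces of particles $l\ne i$ acting on $|p_j|^2p_i^\mu$. Since $\nabla w$ is odd, the last two combine to
\[
\sum_{i,\mu}|p_i|^{2m-2}p_i^\mu\sum_{j,l}(A_{il}^\mu-A_{ij}^\mu)\nabla w_{jl}\cdot p_j,
\]
with $i,j,l$ distinct. The increment of $\vartheta$ gives the admissible factor $R\cdot R^{-1/2}R^{15/4}$. The increment of the arctangent gives $a_{ij}^\mu$ times a function that is bounded with all its derivatives. Up to admissible terms, we arrive at
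\begin{equation}\label{Qdot}
\sum_{i\ne j}\sum_\mu|p_i|^{2m-2}a_{ij}^\mu\Big(2|p_j|^2(p_{ij}^\mu)^2+\sum_{l\ne i,j}\big[w_{jl}(p_i^\mu)^2+p_i^\mu\,v\cdot p_j\big]\Big).
\end{equation}
Here $v=v^\mu_{ijl}$ is a smooth vector with $|v|\lesssim w_{jl}+|\nabla w_{jl}|$. A non-negative function with bounded second derivatives satisfies $|\nabla w|^2\lesssim w$. Hence $|v|^2\le2C_1w_{jl}$ for some $C_1$. The square bracket equals
\[
\tfrac12w_{jl}(p_i^\mu)^2+\Big(\tfrac12w_{jl}-\frac{|v|^2}{4C_1}\Big)(p_i^\mu)^2+C_1\zeta_{jl}\Big|p_j+\frac{p_i^\mu v}{2C_1}\Big|^2-C_1\zeta_{jl}|p_j|^2 .
\]
The last term gives $\sum_j\nu_j\jp{k_j}^2\lesssim R^{9/2}$ and is admissible. Everything else in \eqref{Qdot} is a sum of squares with non-negative coefficients. Deleting two momenta from these squares leaves at most $R^2\sum_j1\lesssim R^{17/4}$, so the corrections in (W2) are admissible. Finally, $a_{ij}^\mu\gtrsim\lambda_ib_i\zeta_{ij}$. This proves the claim.

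\subsection{Absorbing the exchange of energy}
We show that $c_0\mathcal P\succeq X$. For $p,q\in\R^d$ we have
\begin{align*}
|p|^2q-|q|^2p&=q\,\big(p\cdot(p-q)\big)-(p-q)(p\cdot q)+p\,\big(q\cdot(p-q)\big),\\
|p|^{2m-2}q-|q|^{2m-2}p&=|p|^{2m-4}\big(|p|^2q-|q|^2p\big)+|q|^2p\,\big(|p|^{2m-4}-|q|^{2m-4}\big).
\end{align*}
So each component of the bracket in \eqref{X} is a combination of terms $p_i^\alpha p_j^\beta p_{ij}^\mu$ times a monomial of degree $2m-4$. After exchanging $i$ and $j$ where necessary, this monomial has at least $m-2$ factors $p_i$. Thus $X$ is a finite sum of expressions
\[
\sum_{i\ne j}b_ic_{ij}\,fh,\qquad f=p_i^\nu\,p_j^\beta\,p_{ij}^\mu,\quad|\nu|=m-1 .
\]
Here $h$ is a monomial of degree $m-2$ in $(p_i,p_j)$, and $c_{ij}$ is smooth with $c_{ij}^2\lesssim w_{ij}$.

For small $\epsilon_0>0$ we use the inequalities
\begin{align*}
c_{ij}fh&\le\epsilon_0\lambda_i\zeta_{ij}f^2+C\lambda_i^{-1}w_{ij}h^2,\\
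h^2&\le|p_i|^{2m-4}+|p_j|^{2m-4},\\
C\lambda_i^{-1}\Phi_i|p_i|^{2m-4}&\le\epsilon_0\lambda_i\Phi_i^2|p_i|^{2m}+C'\lambda_i^{-3}|p_i|^{2m-8},\\
\Phi_i^2&\lesssim\sum_{j\ne i}\zeta_{ij}(1+\Phi_j^i).
\end{align*}
The last follows as in \eqref{super}. In each of the others, the difference of the two sides is a sum of squares with non-negative coefficients. For the first and third, complete the square. For the second, use that $(\xi^a-\upsilon^a)(\xi^{a'}-\upsilon^{a'})$ is $(\xi-\upsilon)^2$ times a polynomial with non-negative coefficients, where $\xi=|p_i|^2$ and $\upsilon=|p_j|^2$. With their weights, all monomials involved have size at most $R$. After deleting two momenta they have size $R^{-1}$, so the corrections in (W2) are admissible.

The weights of neighbouring particles are comparable. Chaining the four inequalities therefore gives
\[
C\epsilon_0\mathcal P+C\sum_{i\ne j}\lambda_ib_i\zeta_{ij}|p_i|^{2m}+C'\sum_i\lambda_i^{-3}b_i|p_i|^{2m-8}\succeq X,
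\]
where the first constant does not depend on $\epsilon_0$. The two sums have sizes $R^{-1}$ and $R^{153/20-8}=R^{-7/20}$. Both are admissible, and the claim follows for small $\epsilon_0$.

\subsection{The damping is negligible}
Let $\G=\Op(G-Q)+\ell^{-M}$. The last three subsections give
\[
\ii[H,\G]\le C\ell^{-\kappa}(\Gamma+Z)(1+\Gamma).
\]
Up to an operator of order $\ell^{-\kappa}(\Gamma+Z)$, the operator $\G$ equals
\[
\ell^{-M}+\sum_i\Big(b_i+\sum_{|\nu|=m}\frac{m!}{\nu!}\,(p_i^\nu)^*b_i\,p_i^\nu\Big).
\]
For $Q$ we use here $\jp{k}\lesssim R^{3/2}$ from \eqref{count} instead of \eqref{speed}. So $\G$ has order $\Gamma+Z$, and \eqref{sobolev} gives $\G\ge c_1\Gamma-CZ$ with $c_1>0$. Lemma~\ref{rules}(b) then shows that $\re\Gamma\G\ge\frac{c_1}2\Gamma^2-CZ^2$.

By \eqref{Ymom}, $\mathbb E_t(Z+Z^2)\lesssim\ell^{-M}$. For large $\ell$, \eqref{eom} now yields
\[
\partial_t\,\mathbb E_t\G+\tfrac{c_1}2\,\mathbb E_t\Gamma^2\le C\ell^{-\kappa}\,\mathbb E_t\G+C\ell^{-M}.
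\]
The initial moment bounds give $\mathbb E_0\G\lesssim\ell^{-M}+\sum_xb(x)\lesssim\ell^{-M}$. Also $\mathbb E_t\G\ge-C\ell^{-M}$. By Gronwall's lemma,
\[
\int_0^{\ell^\kappa}\mathbb E_t\Gamma^2\,\dd t\lesssim\ell^{\kappa-M}.
\]
Duhamel's formula gives $\|\psi_t-\phi_t\|\le\int_0^t\|\Gamma\phi_s\|\,\dd s$. So for $t\le\ell^\kappa$ the average of $\|\psi_t-\phi_t\|^2$ is $\Or(\ell^{2\kappa-M})$. Together with \eqref{Ymom}, this proves \eqref{claim} and Proposition~\ref{moments}.\qed

\end{document}
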